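\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\DFuk}{D\mathrm{Fuk}}

\begin{document}

\title[Special Lagrangians and stability conditions]{Special Lagrangians and the space of stability conditions of deformed orbifolded conifolds}
\author{Claude}
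\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the correspondence between stable objects and special Lagrangians, predicted by Thomas--Yau and Joyce, for the exact Fukaya category of the deformed conifold and of all deformed orbifolded conifolds. Furthermore we show that every stability condition on the subcategory generated by Lagrangian spheres is geometric. Its stability manifold is the product of $\C$ and the Teichm\"uller space of a punctured sphere.
\end{abstract}

\maketitle

\section{Introduction}

Special Lagrangians are expected to be the stable objects of the Fukaya category. This was proposed by Thomas and Yau \cite{TY}. In the form given by Joyce \cite[Conjecture 3.2]{Joyce}, a holomorphic volume form should determine a Bridgeland stability condition \cite{Bridgeland} whose central charge is the period and whose semistable objects are represented by special Lagrangians.

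Fan, Hong, Lau and Yau \cite{FHLY} studied this on the deformed conifold. They worked in the category generated by two Lagrangian spheres. Their Theorem 1.3 says that one complex structure and its A-flop, the operation mirror to the Atiyah flop, give geometric stability conditions on it. This leaves out the rest of the Fukaya category and all other stability conditions. They also state without proof the expected identification of the singular torus fibers with stable objects.

In this paper we treat these questions for all deformed orbifolded conifolds
\begin{equation}\label{eq:X}
X=\{u_1v_1=f_1(z),\ u_2v_2=f_2(z)\}\subset\C^4\times\C^\times .
\end{equation}
Here $f_1,f_2$ are monic of degrees $k,l\geq1$, and $f_1f_2$ has $n=k+l$ distinct nonzero roots. The deformed conifold is the case $k=l=1$. Write $z=e^{2\pi\ii w}$. We regard the roots as a set $P$ of \emph{marked points} on the flat cylinder $\Sigma=\C/\Z$, and use the holomorphic volume form
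$$\Omega=(2\pi\ii)^{-2}\,d\log u_1\wedge d\log u_2\wedge dw .$$

Let $\cT$ be the universal cover of the space of labelled configurations $P$ modulo translation. It is the Teichm\"uller space of the sphere with $n+2$ punctures. Each $\xi\in\cT$ gives a complex structure and a volume form $\Omega_\xi$. We call $\xi$ \emph{generic} if no line in $\C$ contains three lifts of marked points, except for three lifts of one point. This excludes countably many real hypersurfaces.

Let $\DFuk(X)$ be the derived Fukaya category of all closed exact graded Lagrangians with local systems; Section \ref{sec:fuk} gives the conventions, which allow certain immersions. Let $\cF\subset\DFuk(X)$ be the subcategory generated by the Lagrangian spheres. Our first result is proved in Section \ref{sec:geom}.

\begin{thm}\label{thm:A}
For every $\xi\in\cT$ there is a stability condition $\sigma_\xi$ on $\DFuk(X)$, with the support property and with central charge $\int\Omega_\xi$, such that the following hold.
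\begin{enumerate}
\item Every special Lagrangian brane of phase $\phi$ is semistable of phase $\phi$. It is stable if and only if its local system has rank one.
\item Let $E$ be stable of phase $\phi$. If $\xi$ is generic, or if $E\in\cF$, then $E$ is isomorphic to a special Lagrangian brane of phase $\phi$.
\item For every $\xi$ and every $\epsilon>0$, a stable object of phase $\phi$ is isomorphic to a brane whose phase function takes values in $(\phi-\epsilon,\phi+\epsilon)$.
\end{enumerate}
\end{thm}

No symmetry is assumed in (1). The hypothesis in (2) cannot be dropped, because special Lagrangians break at non-generic $\xi$ (Remark \ref{rem:sharp}). Statement (3) is the weaker form of representability which Joyce allows in his conjecture.

The group $\C$ acts on stability conditions, and $e^\tau\cdot\sigma_\xi$ denotes the one belonging to $e^\tau\Omega_\xi$, with phases raised by $\mathrm{Im}\,\tau/\pi$. We show in Section \ref{sec:space} that $\cF$ has no others.

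\begin{thm}\label{thm:B}
Let $\Stab(\cF)$ be the space of all locally finite stability conditions on $\cF$. The map
$$\C\times\cT\to\Stab(\cF),\qquad(\tau,\xi)\mapsto e^\tau\cdot\sigma_\xi|_{\cF}$$
is an isomorphism of complex manifolds. In particular $\Stab(\cF)$ is contractible, and every stability condition on $\cF$ is geometric.
\end{thm}

\begin{cor}\label{cor:C}
Every spherical object of $\cF$, in particular every Lagrangian sphere in $X$, is isomorphic to a matching sphere which is special for some $\xi$. For a given $\xi$, a matching sphere is $\sigma_\xi$-stable if and only if it is Hamiltonian isotopic to a special Lagrangian.
\end{cor}

On the mirror side, $\cF$ is the derived category of sheaves supported on the central chain of $n-1$ curves in a crepant resolution of $xy=t_1^kt_2^l$. So Theorem \ref{thm:B} also determines the whole stability manifold of that category.

Stable objects were identified with geodesics on flat surfaces by Haiden--Katzarkov--Kontsevich \cite{HKK}. Related results in higher dimension are due to Thomas \cite{Thomas} and Bridgeland--Smith \cite{BS}. More recently Fan \cite{Fan} proved that stable objects are special Lagrangian for certain products, leaving the converse open, and Stoppa \cite{Stoppa} treated Lagrangian spheres in K3 surfaces. For threefold flops, Toda \cite{Toda} and Hirano--Wemyss \cite{HW} described one component of the stability manifold, and Shimpi \cite{Shimpi} proved connectedness when the exceptional curve is irreducible. The first assertion of Corollary \ref{cor:C} is due to Keating--Smith \cite{KS} when $k=l=1$. The analogue of Theorem \ref{thm:B} for $A_n$ surfaces is due to Ishii--Ueda--Uehara \cite{IUU}. To our knowledge, connectedness was not known for the chains of curves considered here.

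Our starting point is the computation of the wrapped Fukaya category by Chan--Pomerleano--Ueda \cite{CPU} and Xie--Li \cite{XL}. Theorem \ref{thm:A} is proved by induction on the dimension of a quiver representation, using the index inequality of Thomas and Yau. For Theorem \ref{thm:B} we show that every stable object of $\cF$ comes from the Fukaya category of the surface $\Sigma\setminus P$, whose objects are curves. The relation between $X$ and this surface was proposed by Lekili--Segal \cite{LS}; see also \cite{EL}. Stability conditions were compared across deformations by Haiden \cite{Haiden} and Kawatani \cite{Kawatani}, and Takeda \cite{Takeda} used self-intersections to constrain stable curves.

As in \cite{FHLY}, ``special'' means of constant phase, and the K\"ahler metric is not Ricci-flat. We work over $\C$ with exact Lagrangians. We prove nothing about non-exact Lagrangians over the Novikov field, or about mean curvature flow.

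\section{Review on deformed orbifolded conifolds and their mirrors}

\subsection{Lagrangians over curves}
A marked point has \emph{type} $j$ if it is a root of $f_j$, and its \emph{height} is $\mathrm{Im}\,w$. We give $X$ the K\"ahler form $\omega$ with potential
$$\rho=|u_1|^2+|v_1|^2+|u_2|^2+|v_2|^2+|z|^2+|z|^{-2}.$$
The $j$-th factor of $T^2$ acts on $(u_j,v_j)$ with weights $(1,-1)$ and preserves $\rho$ and $\Omega$. The moment map $\mu$ has components proportional to $|u_j|^2-|v_j|^2$, and $\mu^{-1}(0)/T^2=\Sigma$.

An \emph{arc} is a path in $\Sigma$ whose endpoints, and no other points, are marked. A \emph{loop} is an arc with equal endpoints. A \emph{circle} is a simple closed curve in $\Sigma\setminus P$ which is not contractible in $\Sigma$. For a circle, or an arc without self-crossings, put
$$L_\gamma=\mu^{-1}(0)\cap w^{-1}(\gamma).$$
Near an endpoint of type $1$, this is the product of an orbit of the second factor of $T^2$ and a smooth disc $v_1=e^{\ii\alpha(|u_1|^2)}\bar u_1$, and similarly for type $2$. So $L_\gamma$ is Lagrangian. It is a \emph{matching sphere} $S^3$ if the endpoints have different types, and $S^1\times S^2$ if they are distinct of the same type. A loop gives an immersed $S^1\times S^2$, and a circle gives $T^3$.

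With $\vartheta_j=\arg u_j$ we have $\Omega|_{L_\gamma}=(2\pi)^{-2}d\vartheta_1\wedge d\vartheta_2\wedge dw$. Hence a grading of $L_\gamma$ is a phase function $\phi$ on $\gamma$ with $\dot\gamma\in\R_{>0}e^{\pi\ii\phi}$, and $\int_{L_\gamma}\Omega=\int_\gamma dw$. The shift $[1]$ adds $1$ to $\phi$. A \emph{geodesic} is a straight arc or a horizontal circle.

\subsection{The Fukaya category}\label{sec:fuk}
Adding $\kappa\log|z|$ to $\rho$ does not change $\omega$. It changes the Liouville form $\lambda$ by a multiple of $d\arg z$, which spans $H^1(X;\R)$. The critical points of these potentials lie in $\mu^{-1}(0)$, where $\rho=2|f_1|+2|f_2|+|z|^2+|z|^{-2}$, so they stay bounded locally uniformly in $(\xi,\kappa)$. We obtain a family of Liouville manifolds over the contractible space $\cT\times\R$. Deformation identifies their derived wrapped Fukaya categories, graded by $\Omega$, with a single $\C$-linear category $\cW$.

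A \emph{brane} is a closed connected graded spin Lagrangian, exact for some $\kappa$, with a complex local system of finite rank. We allow generically injective immersions which lift to embeddings in the double cover $z=\tilde z^2$. These bound no holomorphic teardrops. The corresponding object is the push-forward of the lift, and its Floer complexes are computed on the cover. Every brane defines an object of $\cW$, which is unchanged by continuous deformations of the brane and of $(\xi,\kappa)$. We let $\DFuk(X)\subset\cW$ be the triangulated subcategory generated by branes.

The form $\lambda$ vanishes on the orbits in $\mu^{-1}(0)$. So $L_\gamma$ is exact for every $\kappa$ if $\gamma$ is an arc, and for one $\kappa$ if $\gamma$ is a circle. The objects it defines depend only on the graded isotopy class of $\gamma$.

\subsection{The noncommutative mirror}
For $\theta\in(0,1)$, call $(\xi,\theta)$ \emph{regular} if no line of direction $e^{\pi\ii\theta}$ in $\Sigma$ contains two marked points. These lines then order the lifts of the marked points from left to right as $p_j\in\C$, $j\in\Z$, with $p_{j+n}=p_j+1$. Let $\ell_j$ be such a line between $p_j$ and $p_{j+1}$. A graded curve is \emph{monotone} if its phase lies in $(\theta-1,\theta)$. Every geodesic has a monotone grading.

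The monotone segments $\gamma_j=[p_j,p_{j+1}]$, $j\in\Z/n$, are the \emph{edges} of a \emph{necklace} $N$. By this we mean an isotopy class of non-contractible simple closed curves through all marked points. A necklace determines a marking of $(\Sigma,P)$. So for fixed $\theta$, the points $\xi$ with necklace $N$ form a \emph{chamber}. It is parametrized by the vectors $p_{j+1}-p_j$, which are arbitrary with phases in $(\theta-1,\theta)$ and sum $1$. In particular the heights can be chosen freely within a chamber.

Let $B=\C[s_1^{\pm1},s_2^{\pm1}]$, and put $h_j=s_r-1$ if $p_j$ has type $r$. Let $\cA$ be the path algebra over $B$ of the quiver with vertices $j\in\Z/n$ and arrows $a_j\colon j-1\to j$ and $b_j\colon j\to j-1$, modulo
\begin{equation}\label{eq:rel}
a_jb_j=h_je_j,\qquad b_ja_j=h_je_{j-1}.
\end{equation}
It is free over $B$, on the paths which use only $a$'s or only $b$'s. Its center is $R=B[x,y]/(xy-h_1\cdots h_n)$, where $x$ and $y$ are the sums of the $n$-cycles in the $a$'s and in the $b$'s.

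\begin{thm}[\cite{CPU} for $k=l=1$; {\cite[Theorem 1 and Section 3]{XL}}]\label{thm:hms}
The manifold $X$ is the cyclic plumbing of the $T^*L_{\gamma_j}$. The cocore $D_j$ lies over $\ell_j$, and meets each orbit in $\mu^{-1}(0)$ over $\ell_j$ once and transversely. The cocores generate $\cW$, and their wrapped Floer algebra is $\cA$, in degree zero. Thus
$$\Psi=\textstyle\bigoplus_jCW^*(D_j,-)\colon\cW\to D^b\mathrm{mod}\,\cA$$
is an equivalence. Both sides are equivalent to the derived category of a crepant resolution of $\mathrm{Spec}\,R$.
\end{thm}

This is the case of \cite{XL} in which each vanishing cycle is one of two basis vectors of $H_1(T^2)$. We have chosen the signs of the $s_r$ for convenience. The functor $\Psi$ depends only on $N$, and we suppress it from the notation.

Let $\cC\subset\cW$ consist of the objects whose morphisms from any other object have finite total dimension. It contains $\DFuk(X)$, and the finite-dimensional $\cA$-modules form a heart $\cH_N\subset\cC$. The classes $[L_{\gamma_j}]$ are a basis of $H_3(X;\Z)$ dual to the cocores. Hence the period of a brane, multiplied by its rank, is given by
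\begin{equation}\label{eq:Z}
Z_\xi(M)=\sum_{j\in\Z/n}(p_{j+1}-p_j)\dim M_j ,
\end{equation}
where for a complex $\dim$ means Euler characteristic. We write $\delta=(1,\dots,1)$, so that $Z_\xi(\delta)=1$.

If $\gamma$ is monotone, all points of $D_j\cap L_\gamma$ have degree zero. So a rank one brane on $L_\gamma$ lies in $\cH_N$, and its dimension vector is $(\#\gamma\cap\ell_j)_j$. Taking coefficients in $\C[H_1(L_\gamma)]$ shows that these modules form an algebraic family over the torus of rank one local systems.

\section{Special Lagrangians and Lagrangian spheres}

\subsection{Special Lagrangians and their Floer cohomology}

\begin{prop}\label{prop:slag}
The special Lagrangian branes are exactly the branes on $L_\gamma$ for geodesics $\gamma$.
\end{prop}

\begin{proof}
The $L_\gamma$ are special by Section 2.1. Conversely let $L$ be special of phase $\phi$, and let $V$ generate a factor of $T^2$, with Hamiltonian $\mu_V$. McLean's calculation \cite{McLean} gives
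$$\iota_V\mathrm{Im}(e^{-\pi\ii\phi}\Omega)|_L=\pm F*d\mu_V|_L$$
for a positive function $F$. The left side is closed, since $V$ preserves $\Omega$. By Stokes' theorem $\int_LF|d\mu_V|^2=0$. So $\mu_V$ is constant on $L$, and $V$ is tangent to $L$. The integral of $\lambda$ over an orbit of $V$ is a nonzero multiple of $\mu_V$, so exactness gives $L\subset\mu^{-1}(0)$.

Away from $P$, therefore, $L$ is locally the preimage of a straight line. Over a marked point of type $1$, the tangent space of $L$ meets the $(u_1,v_1)$-plane in an invariant Lagrangian plane, which has the form $v_1=e^{\ii\alpha}\bar u_1$. So the line ends at that point. The same holds for type $2$. Since $L$ is compact and connected, the line is a geodesic $\gamma$. Since $L$ is generically injective, $L=L_\gamma$.
\end{proof}

The first part of the next lemma is the index inequality of \cite{TY}, for clean intersections.

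\begin{lemma}\label{lem:floer}
\begin{enumerate}
\item Let $\gamma,\gamma'$ be distinct geodesics, not both circles, with phases $\phi\geq\phi'$. Then $HF^{\leq0}(L_\gamma,L_{\gamma'})=0$ for all local systems.
\item For a geodesic $\gamma$, the rank one branes on $L_\gamma$ are pairwise non-isomorphic.
\item If a circle $\gamma$ crosses the arc of a matching sphere exactly once, then some rank one brane on $L_\gamma$ has nonzero Floer cohomology with the sphere.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) both Lagrangians are exact for a common $\kappa$. They meet cleanly, in a $2$-torus over each crossing and in a circle for each pair of ends at a marked point. By \cite{Pozniak} there is a spectral sequence converging to $HF^*$, in which a component $C$ contributes $H^{*-d}(C)$ with local coefficients. Here
$$d=\phi-\phi'+\tfrac1\pi\textstyle\sum_r\alpha_r,$$
where $\alpha_r\in(0,\pi)$ are the angles in the $3-\dim C\geq1$ normal directions. So $d>0$, which proves (1).

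For (2), $HF^0$ between local systems $\nabla,\nabla'$ on $L_\gamma$ is $H^0(\mathrm{Hom}(\nabla,\nabla'))$. For a loop there is a further summand from the two lifts to the double cover, and it vanishes by (1). In (3) the intersection is a single $2$-torus, and we choose the holonomy so that its local coefficients are trivial.
\end{proof}

\subsection{The subcategory generated by spheres}
Call $E$ a \emph{brick} if $\Hom^{<0}(E,E)=0$ and $\Hom^0(E,E)=\C$. Stable objects and spherical objects are bricks.

\begin{lemma}\label{lem:descent}
Let $A$ be a flat algebra over a commutative $\C$-algebra $K$, and let $E\in D^b(A)$ be a brick. Then $K$ acts on $E$ by a character, and $E$ is the restriction of an object of $D^b(A\otimes_K\C)$.
\end{lemma}

\begin{proof}
Let $Q$ be a projective resolution of $E$, and put $G=\tau_{\leq0}\mathrm{End}^\bullet_A(Q)$. The map $G\to H^0(G)=\C$ is a quasi-isomorphism of dg $K$-algebras. By flatness, $A\otimes_KG\to A\otimes_K\C$ is a quasi-isomorphism, so restriction along it is an equivalence of derived categories. Now $Q$ is a dg module over $A\otimes_KG$. Hence it is quasi-isomorphic, over this algebra and so over $A$, to a complex of $A\otimes_K\C$-modules.
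\end{proof}

The category $\cC$ is the orthogonal direct sum of its subcategories $\cC_\fm$ supported at the maximal ideals $\fm\subset R$. Put $\fm_0=(s_1-1,s_2-1,x,y)$. The simple modules in $\cC_{\fm_0}$ are the one-dimensional modules $S_j$ at the vertices, with $s_1=s_2=1$.

\begin{lemma}\label{lem:F}
We have $\cF=\cC_{\fm_0}$. The module $S_j$ is $L_{\gamma_j}$ with a rank one local system, the only one for which this brane lies in $\cF$.
\end{lemma}

\begin{proof}
A Lagrangian sphere $E$ is a brick, so it is supported at a single $\fm$. Suppose $\fm\neq\fm_0$. If $x\notin\fm$, then $\cA[x^{-1}]$ is a matrix algebra over $B[x^{\pm1}]$, and likewise for $y$. If $s_r-1\notin\fm$, invert this element and divide each $b_j$ of type $r$ by it; then $s_r$ disappears from \eqref{eq:rel}. In every case the localization of $\cA$ has the form $A'\otimes_\C K$, where $K$ is the ring of a smooth affine curve. By Lemma \ref{lem:descent}, $E=E'\boxtimes\C$. The K\"unneth formula gives $\Hom^1(E,E)\neq0$, a contradiction. So $\cF\subset\cC_{\fm_0}$.

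Given $j$, let $i\leq j$ be maximal such that $p_i$ and $p_{j+1}$ have different types. A monotone arc from $p_i$ to $p_{j+1}$ gives a sphere with composition factors $S_i,\dots,S_j$. Induction on $j-i$ shows that $S_j\in\cF$.

Finally, the one-dimensional modules at the vertex $j$ are parametrized by $\{h_j=h_{j+1}=0\}$. If the types differ this is a point, and $L_{\gamma_j}$ is a sphere. Otherwise it is $\C^\times$, and by Lemma \ref{lem:floer}(2) the branes on $L_{\gamma_j}$ give an injective morphism $\C^\times\to\C^\times$. An injective morphism between algebraic tori of equal dimension is monomial, hence bijective.
\end{proof}

\section{Geometric stability conditions}\label{sec:geom}

Fix $\theta$ and a necklace $N$, and let $\xi$ vary in the chamber of $N$. The heart $\cH_N$ has finite length, and \eqref{eq:Z} takes its values in a closed sector with phases in $(\theta-1,\theta)$. So $(Z_\xi,\cH_N)$ defines a stability condition $\sigma_\xi$ on $\cC$, with the support property for dimension vectors. It depends continuously on $\xi$.

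\subsection{Stable modules}
We need only a necessary condition for stability. For $k=l=1$ the stable modules were classified by Nagao--Nakajima \cite{NN}.

On a stable module $M$, the pair $s=(s_1,s_2)$ acts by scalars. Call $p_j$ \emph{visible} if $h_j(s)=0$. At an invisible point, $a_j$ is invertible and determines $b_j$, so these arrows can be contracted. If some point is visible, what remains is a module over a string algebra. By \cite{BR,CB} it is a string module or a band module. The relations $a_jb_j=b_ja_j=0$ force the defining word to run around the quiver in one direction.

Thus a string is given by visible points $p_i,p_j$ with $i<j$. It has a basis $m_i,\dots,m_{j-1}$ with $m_r\in M_r$. Each visible $p_r$ with $i<r<j$ is labelled either \emph{up}, meaning $a_rm_{r-1}=m_r$ and $b_rm_r=0$, or \emph{down}, meaning $b_rm_r=m_{r-1}$ and $a_rm_{r-1}=0$. A band is given by a primitive periodic sequence of such labels and an invertible Jordan block. If no point is visible, $M$ is a module over $\C[x^{\pm1}]$, which we also call a band.

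For $U\subset P$, let $Y_U$ be the set of isomorphism classes of modules of dimension vector $\delta$ with $a_j\neq0$ for $p_j\in U$ and $b_j\neq0$ for $p_j\notin U$. It is a torus $(\C^\times)^3$, with coordinates $s_1$, $s_2$ and $\prod_Ua_j/\prod_{P\setminus U}b_j$. Call $U$ \emph{upper} if its points are strictly higher than all other marked points.

\begin{prop}\label{prop:stable}
\begin{enumerate}
\item If a string from $p_i$ to $p_j$ is stable, then no visible point lies in the interior of $[p_i,p_j]$. The string is determined by $i$, $j$ and $s$, and we denote it by $M(i,j;s)$. If $i\equiv j \bmod n$, then $j=i+n$.
\item A stable band has dimension vector $\delta$, and its up points are strictly higher than its down points. If $\xi$ is generic or $s=(1,1)$, it lies in $Y_U$ for an upper set $U$.
\item If all modules in $Y_U$ are stable, then $U$ is upper.
\end{enumerate}
\end{prop}

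\begin{proof}
The string has central charge $p_j-p_i$. If $p_r$ is up, then $m_r,\dots,m_{j-1}$ span a submodule of charge $p_j-p_r$. Stability forces $p_r$ to lie strictly to the left of the oriented segment $[p_i,p_j]$. If $p_r$ is down, the submodule spanned by $m_i,\dots,m_{r-1}$ forces it to lie strictly to the right. This proves (1).

A stable band has phase $0$, and its Jordan block has size one. Suppose that $p_i$ is up and $p_j$ is down. Translating by the period, we may assume that $j-i$ is positive and less than the period. Then $m_i,\dots,m_{j-1}$ span a proper submodule of charge $p_j-p_i$, so $p_j$ is strictly lower than $p_i$. In particular the label depends only on the point of $\Sigma$, and the period is $n$. At invisible points both arrows are nonzero, and for generic $\xi$ all heights are distinct. This gives (2). For (3), apply (2) to a module in $Y_U$ with $s=(1,1)$.
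\end{proof}

\subsection{Transformation of special Lagrangians}

\begin{lemma}\label{lem:arcs}
Let $i\not\equiv j\bmod n$, and suppose that $\gamma=[p_i,p_j]$ is a geodesic whose rank one branes are stable. Then they exhaust the stable modules with their dimension vector.
\end{lemma}

\begin{proof}
The dimension vector is not a multiple of $\delta$, and it determines $(i,j)$ up to translation by $n$. So the stable modules in question are strings $M(i,j;s)$ with $s\in\{h_i=h_j=0\}$. This set is a point if $L_\gamma=S^3$ and is $\C^\times$ otherwise. The branes give an injective morphism to it from a torus of the same dimension, hence a bijection.
\end{proof}

Let $T_U$ be the torus over a monotone circle which passes below the points of $U$ and above the other marked points. Its branes do not depend on $\xi$ in the chamber. When $U$ is upper, we take the circle to be horizontal.

\begin{lemma}\label{lem:tori}
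Suppose that, for every generic $\xi$ in the chamber, the rank one branes over horizontal circles are stable. If $U\neq\emptyset,P$, then the rank one branes on $T_U$ are exactly the modules in $Y_U$. Those on $T_\emptyset$ and $T_P$ give $Y_\emptyset$ and $Y_P$, in some order.
\end{lemma}

\begin{proof}
Choose a generic $\xi$ for which $U$ is upper. The branes form an injective family of stable modules of dimension vector $\delta$ over $(\C^\times)^3$. The arrows act by Laurent polynomials. The elements $s_1,s_2$ act by units, that is, by multiples of monomials.

For fixed $s$, the modules of dimension vector $\delta$ form finitely many curves and points. So the fibers of $s\colon(\C^\times)^3\to(\C^\times)^2$ are one-dimensional, and $s$ is surjective. When no point is visible the module is determined by $x$. So a general fiber, which is a disjoint union of copies of $\C^\times$, is mapped injectively to $\C^\times$ by $x$, and must be connected. It follows that $s_1,s_2$ extend to a monomial coordinate system. Hence $h_j$ is an irreducible Laurent polynomial, and by \eqref{eq:rel} exactly one of $a_j,b_j$ is a unit. The family therefore lies in a single $Y_{U'}$. Being injective, it is all of $Y_{U'}$.

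By Proposition \ref{prop:stable}(3), $U'$ is upper at every generic point of the chamber at which $U$ is upper. We may permute the heights within $U$ and within its complement, so $U'\in\{U,\emptyset,P\}$.

Suppose $U\neq\emptyset,P$. There are two marked points of different types on opposite sides of the circle, and a segment between them gives a matching sphere. By Lemmas \ref{lem:floer}(3) and \ref{lem:F}, some brane on $T_U$ is supported at $\fm_0$. But $x$ is invertible on $Y_P$, and $y$ is invertible on $Y_\emptyset$. So $U'=U$.

It remains to show that $T_\emptyset$ and $T_P$ do not give the same set. Suppose both give $Y_P$; the case of $Y_\emptyset$ is the same with $y$ in place of $x$. Taking supports identifies $Y_P$ with $O=\{x\neq0\}\subset\mathrm{Spec}\,R$, which has coordinates $s_1,s_2,x$. Autoequivalences of $\cW$ act on its center $R$. In particular, tensoring with rank one local systems on $X$ gives an algebraic action of $\C^\times$ on $R$. It acts freely on $O$, by rescaling a holonomy. It fixes $\fm_0$, because it fixes spheres. Units on $O$ are weight vectors, so $s_1,s_2$ have weight zero and $x$ has nonzero weight.

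Now deform $P$ so that $w\mapsto-w$ preserves the points of each type. This does not change the branes on $T_\emptyset$ and $T_P$. With suitable signs,
$$\psi(z,u_j,v_j)=(z^{-1},\pm z^{-\deg f_j}u_j,v_j)$$
is then an automorphism of $X$ with $\psi^*\Omega=-\Omega$. The linear path from $\rho$ to $\psi^*\rho$ consists of $T^2$-invariant potentials. So $\psi$ induces an autoequivalence of $\cW$ which exchanges the branes on $T_\emptyset$ and $T_P$, up to shift. Hence $\psi$ preserves $O$, and $\psi^*x\in R$ is a unit on $O$. This gives $\psi^*x=c\,s_1^{m_1}s_2^{m_2}x^m$, with $m\geq0$ since $x$ is not a unit of $R$. But $\psi$ acts by $-1$ on $H_1(X)$ and so reverses weights, which forces $m=-1$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
All branes in this proof have rank one, until the last paragraph.

\emph{Step 1: generic $\xi$.} We prove the following by induction on $d$, for all generic $\xi$ in the chamber at once.
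\begin{itemize}
\item[(a$_d$)] A brane of dimension $d$ over a monotone geodesic is stable.
\item[(b$_d$)] Every stable module of dimension $d$ is such a brane.
\end{itemize}

Suppose that a brane $M$ as in (a$_d$), over $\gamma$, is not stable. It has a proper stable submodule $M'$ whose phase is at least that of $M$. By induction $M'$ is a brane over a geodesic $\gamma'$. Since $\dim M'<\dim M$, the two geodesics are distinct and are not both circles. The inclusion $M'\to M$ contradicts Lemma \ref{lem:floer}(1). This proves (a$_d$).

We deduce (b$_d$) from Proposition \ref{prop:stable}. For a string with $i\not\equiv j$, genericity makes $[p_i,p_j]$ a geodesic, and Lemma \ref{lem:arcs} applies. For bands, $d=n$ and Lemma \ref{lem:tori} applies. There remain the strings $M(i,i+n;s)$.

Consider the horizontal loop at a marked point $p$. Its branes are stable, of dimension vector $\delta$. They are orthogonal to all branes over horizontal circles, as the Lagrangians are disjoint, so they are not bands. Each is thus a string $M(i,i+n;s)$, where $i\in\Z/n$ is the unique index with $a_i=b_i=0$. This is a closed condition, so $i$ is constant in the family. The resulting morphism $\C^\times\to\{h_i=0\}\cong\C^\times$ is injective, hence bijective. Loops at different points are disjoint, so they give different $i$. There are $n$ loops, so all $i$ occur. This proves (b$_d$).

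\emph{Step 2: independence of $\theta$.} For generic $\xi$, Step 1 describes the stable objects and their phases without reference to $\theta$. So $\sigma_\xi$ does not depend on $\theta$. By continuity the same holds for all $\xi$, and $\xi\mapsto\sigma_\xi$ is continuous on $\cT$. The stable objects generate $\cC$, so $\cC=\DFuk(X)$.

\emph{Step 3: arbitrary $\xi$.} A geodesic persists under small changes of $\xi$. So a brane $M$ over it is stable at all nearby generic points, and semistable at all nearby points. Suppose that a nonzero proper submodule $M'$ has the same phase as $M$ at $\xi$. The imaginary part of the holomorphic function $Z(M')/Z(M)$ then has a local maximum at $\xi$, so the function is constant. Hence the two dimension vectors are proportional. This is impossible, since that of $M$ is primitive. So $M$ is stable.

Conversely let $M$ be stable at $\xi$. Its submodules have finitely many dimension vectors, so it is stable near $\xi$. Therefore it is a brane over a geodesic for generic $\xi'$ arbitrarily close to $\xi$. Move the marked points back to $\xi$ by a diffeomorphism of $\Sigma$ which is $C^1$-close to the identity. The image of the geodesic has almost constant phase, which proves (3).

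Suppose further that $M\in\cF$, so that all marked points are visible. If $M$ is a string with $i\not\equiv j$, or a band, then Proposition \ref{prop:stable} and Lemmas \ref{lem:arcs} and \ref{lem:tori} show that it is a brane over a geodesic at $\xi$. For the remaining strings, let $I$ be the set of marked points which are alone at their height. If $M(i,i+n;(1,1))$ is stable, then $p_i\in I$. The loop at each $p\in I$ is a geodesic, and its branes are stable at $\xi$. So the injection $p\mapsto p_i$ of Step 1, taken at a nearby generic point, maps $I$ into $I$, and hence onto $I$. This completes (2).

Finally, by Proposition \ref{prop:slag} any special Lagrangian brane is a local system on some $L_\gamma$. The fundamental group of $L_\gamma$ is abelian, so the brane is an iterated extension of rank one branes of the same phase. This gives (1). \qed

\begin{remark}\label{rem:sharp}
Take $k=l=1$ with both marked points at the same height. Consider a module of dimension vector $\delta$ with $s_1=1\neq s_2$, in which both arrows of type $1$ vanish. It is simple, hence stable. The only special Lagrangians in its class are $T_\emptyset$ and $T_P$, on which $x$ or $y$ is invertible. So it is not a special Lagrangian brane. Its representatives in Theorem \ref{thm:A}(3) converge to a union of two special spheres.
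\end{remark}

\section{The space of stability conditions}\label{sec:space}

\subsection{Reduction to the punctured cylinder}
Let $\mathcal S$ be the derived wrapped Fukaya category of $\Sigma\setminus P$, graded by the horizontal line field. A \emph{curve} now means an immersed, homotopically nontrivial curve without contractible loops. It either is closed and primitive, or joins two punctures, the two ends of $\Sigma$ being counted as punctures. We use the following standard description. For objects see \cite[Theorem 4.3]{HKK}, and for morphisms see also \cite[Theorem 4.1]{CHS} and \cite[Theorem 3.3]{OPS}.

\begin{thm}\label{thm:surface}
\begin{enumerate}
\item The indecomposable objects of $\mathcal S$ correspond bijectively to isotopy classes of graded curves $\gamma$ with an indecomposable local system. We write $E_\gamma$ for the object.
\item Put curves with rank one local systems in minimal position. Each crossing, including a self-crossing, gives two morphisms in opposite directions, of degrees $d$ and $1-d$. Each counterclockwise turn between two ends at a marked point gives a morphism. Degrees of turns are additive, and a full turn has degree $2$. Between straight curves of phases $\phi$ and $\phi'$, a turn through the angle $\alpha$ has degree $\phi-\phi'+\alpha/\pi$.
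\item These morphisms and the identities are linearly independent. They span the morphisms between arcs. Disjoint non-isotopic curves are orthogonal.
\item Smoothing two arcs along a turn of degree one gives the corresponding extension.
\end{enumerate}
\end{thm}

Fix a necklace $N_0$ with algebra $\cA$, and put $\bar\cA=\cA/(s_1-1,s_2-1)$. Let $\bar\cF\subset D^b(\bar\cA)$ be generated by the $S_j$, and let $\iota_*\colon\bar\cF\to\cF$ be restriction of scalars.

The algebra $\bar\cA$ has quadratic monomial relations, so it is Koszul. Hence the derived endomorphism algebra of $\bigoplus S_j$ is formal. It is the quadratic dual of $\bar\cA$, whose basis is given by the paths alternating between $a_j^*$ and $b_j^*$ for a fixed $j$. This is exactly the algebra of turns between the edges of $N_0$. That algebra has no higher products, since the edges bound no polygon. We may therefore identify $\bar\cF$ with the subcategory of $\mathcal S$ generated by the edges of $N_0$, with $S_j=E_{\gamma_j}$.

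Objects of $\bar\cF$ are orthogonal to all circles near the ends of $\Sigma$. So their curves neither run to an end nor are isotopic to such a circle. We have $K(\cF)=K(\bar\cF)=H_1(\Sigma,P)$. Pairing with the lines $\ell_j$ shows that the class of $E_\gamma$, in rank one, is $[\gamma]$.

\begin{lemma}\label{lem:compare}
For $E,F\in\bar\cF$, we have $\Hom^{<0}(E,F)=0$ if and only if $\Hom^{<0}(\iota_*E,\iota_*F)=0$. In that case $\iota_*$ is bijective on $\Hom^0(E,F)$ and injective on $\Hom^1(E,F)$. Every brick in $\cF$ is $\iota_*E_\gamma$ for a curve $\gamma$ without self-crossings, with a local system of rank one.
\end{lemma}

\begin{proof}
Since $\cA$ is flat over $B$, the Koszul complex of $(s_1-1,s_2-1)$ shows that the complex of bimodules $\bar\cA\otimes^L_\cA\bar\cA$ has cohomology $\bar\cA\otimes\wedge^q\C^2$ in degree $-q$. Adjunction gives a spectral sequence
$$E_2^{p,q}=\Hom^p(E,F)\otimes\wedge^q\C^2\ \Longrightarrow\ \Hom^{p+q}(\iota_*E,\iota_*F).$$
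If $p$ is minimal with $\Hom^p(E,F)\neq0$, then $E_2^{p,0}$ is the only term of total degree at most $p$, and both $E_2^{p,0}$ and $E_2^{p+1,0}$ survive. This proves the first two assertions.

By Lemma \ref{lem:descent}, a brick in $\cF$ has the form $\iota_*E$. Then $E$ is a brick, so $E=E_\gamma$. An indecomposable local system of higher rank would give a nilpotent endomorphism. A self-crossing would give an endomorphism of degree at most zero independent of the identity. So neither occurs.
\end{proof}

For an edge $\gamma$ of any necklace, write $L_\gamma$ also for the brane on it which lies in $\cF$. By Lemma \ref{lem:F}, the edges of $N$ are the simple objects of the heart $\cH_N\cap\cF$.

\begin{prop}\label{prop:edges}
For every edge $\gamma$ of every necklace, $E_\gamma\in\bar\cF$ and $\iota_*E_\gamma\cong L_\gamma$.
\end{prop}

\begin{proof}
This holds for $N_0$. Take $\theta=1/2$. Any two chambers are joined by a path in $\cT$ which crosses finitely many walls, on each of which exactly two marked points share a vertical line. So it suffices to pass from a necklace $N$ to an adjacent one $N'$.

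On the wall one edge $\beta$ of $N$ is vertical, and $\beta'=\beta[\pm1]$ is an edge of $N'$. The claim for $\beta'$ follows from that for $\beta$. Every other edge $\gamma$ of $N'$ is straight and non-vertical on the wall, so it is monotone on both sides. Hence $L_\gamma\in\cH_N$. Such a $\gamma$ is also obtained from a chain of consecutive edges of $N$ by smoothing turns of degree one. So $E_\gamma\in\bar\cF$, and $E=\iota_*E_\gamma$ lies in $\cH_N$ and has the same class as $L_\gamma$.

Consider the simple objects of $\cH_{N'}\cap\cF$. Those other than $L_{\beta'}$ lie in $\cH_N$, so they have no morphisms of negative degree to or from $E$. The same is true of $L_{\beta'}=\iota_*E_{\beta'}$ by Lemma \ref{lem:compare}, since turns between edges of $N'$ have positive degree. Hence $E\in\cH_{N'}\cap\cF$. Its class is that of the simple object $L_\gamma$, so $E\cong L_\gamma$.
\end{proof}

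\begin{prop}\label{prop:hearts}
Every bounded heart of finite length in $\cF$ is a shift of $\cH_N\cap\cF$ for a unique necklace $N$.
\end{prop}

\begin{proof}
The simple objects form a basis of $K(\cF)$. They are bricks, and there are no morphisms of degree at most zero between distinct ones. By Lemma \ref{lem:compare} they come from $n$ curves whose classes form a basis of $H_1(\Sigma,P)$. By Theorem \ref{thm:surface}, these curves have no crossings and all turns between them have positive degree. A full turn has degree $2$, so at most two ends meet at any marked point.

The boundaries of the curves span the reduced homology of $P$. So $n-1$ of them form a spanning tree, and this tree is a path. Suppose that the last curve is closed. It lies in the complement of the path, which is a pair of pants. It is then either null-homologous or parallel to an end of $\Sigma$, and both cases are excluded. So it is an arc, and it must join the two ends of the path. The resulting simple closed curve has nonzero class, so it is a necklace $N$.

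The two turns between consecutive edges have positive degrees with sum $2$, so both have degree one. Straightening $N$ to a horizontal circle, we see that all edges have the same phase. So their gradings are the standard ones up to a common shift. By Proposition \ref{prop:edges}, the heart is a shift of $\cH_N\cap\cF$.

By Lemma \ref{lem:compare}, $\iota_*E_\gamma$ determines $E_\gamma$, and so it determines the graded isotopy class of $\gamma$. Hence the heart determines $N$ and the shift.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
The stability condition $\sigma_\xi$ restricts to the direct summand $\cF$. The map in the theorem is continuous, and its composite with the central charge is the local biholomorphism $(\tau,\xi)\mapsto(e^\tau(p_{j+1}-p_j))_j$. It remains to show that it is bijective.

Let $\sigma$ be a locally finite stability condition with central charge $Z$. By Lemma \ref{lem:compare}, the class of a stable object is that of an arc or a closed curve. Modulo $\delta$ there are finitely many such classes. So the central charges of stable objects lie in finitely many arithmetic progressions with difference $Z(\delta)$. They form a discrete set, whose directions can accumulate only at $\pm Z(\delta)$. After rotating $\sigma$, we may assume that no stable object has phase within $\epsilon$ of an integer. Then $\mathrm{Im}\,Z$ is bounded below by a positive constant on the nonzero objects of the heart, so the heart has finite length.

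By Proposition \ref{prop:hearts}, after a further shift the heart is $\cH_N\cap\cF$. The numbers $Z(S_j)$ lie in the open upper half plane, and hence so does their sum $Z(\delta)$. Acting by $\C$, we arrange that $Z(\delta)=1$ and that the $S_j$ have phases in $(\theta-1,\theta)$ for some $\theta\in(0,1)$. Let $\xi$ be the point in the chamber of $N$ with $p_{j+1}-p_j=Z(S_j)$. Then $\sigma$ and $\sigma_\xi$ have the same heart and central charge. This proves surjectivity.

Suppose that $e^\tau\cdot\sigma_\xi=e^{\tau'}\cdot\sigma_{\xi'}$ on $\cF$. Evaluating on $\delta$ shows that $\tau-\tau'\in2\pi\ii\Z$, so $\sigma_\xi$ and $\sigma_{\xi'}$ differ by an even shift. Choose $\theta$ regular for both points. By Proposition \ref{prop:hearts} the two necklaces agree and the shift is zero. So $\tau=\tau'$, and $\xi,\xi'$ lie in one chamber and have the same edge vectors. Hence $\xi=\xi'$. \qed

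\subsection{Spheres and A-flops}

\begin{proof}[Proof of Corollary \ref{cor:C}]
A spherical object is $\iota_*E_\gamma$ as in Lemma \ref{lem:compare}, and $\Hom^1(E_\gamma,E_\gamma)=0$. This excludes closed curves, whose holonomy can be deformed. It also excludes loops, whose two turns must both have degree one. So $\gamma$ is an embedded arc with distinct endpoints. Any such arc is, up to shift, an edge of a necklace $N$. By Proposition \ref{prop:edges} the object is $L_\gamma$, which is a sphere since $H^1(L_\gamma)=0$. It is special throughout the chamber of $N$.

If a matching sphere $L_\gamma$ is $\sigma_\xi$-stable, then $L_\gamma\cong L_{\gamma'}$ for a geodesic $\gamma'$ by Theorem \ref{thm:A}(2). Comparing classes, $\gamma'$ is an arc with the same endpoints. Then $E_\gamma\cong E_{\gamma'}$, so the arcs are isotopic. The resulting Lagrangian isotopy of spheres is Hamiltonian. The converse is Theorem \ref{thm:A}(1).
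\end{proof}

\begin{remark}
The A-flop of \cite{FHLY} along a special matching sphere rotates its segment through the angle $\pi$. This defines a path in $\cT$ from $\xi$ to a point $\xi^\dagger$, and the flop of $\sigma_\xi$ is $\sigma_{\xi^\dagger}$. Thus \cite[Theorem 1.3]{FHLY} concerns two points of $\cT$ for $k=l=1$. By Theorem \ref{thm:A} its conclusion holds after any sequence of A-flops, for all $k$ and $l$.
\end{remark}

\end{document}
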